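\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{question}{Question}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\length}{length}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HS}{\mathbb R^{n+1}_+}
\newcommand{\Hn}{\mathcal H^n}
\newcommand{\avg}[1]{\frac{1}{|#1|}\int_{#1}}
\numberwithin{equation}{section}

\begin{document}

\title[An F.\ and M.\ Riesz theorem in space]{An F.\ and M.\ Riesz theorem for quasiconformal mappings in space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the averaged derivative of a quasiconformal mapping of $\HS$, $n\geq2$, satisfies a sub-mean value inequality with an exponent $p<1$. The same holds for quasisymmetric mappings of $\R^n$ onto arbitrary metric spaces. It follows that quasiconformal boundary values of bounded variation belong to $W^{1,1}_{\loc}$, and that a quasisymmetric mapping is absolutely continuous on almost every line whose image is rectifiable. These statements fail for $n=1$. We also determine, in every dimension, exactly which integrability conditions on the area density of the image surface force a positive answer to Gehring's inverse absolute continuity problem.
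\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper concerns the extent to which the F.\ and M.\ Riesz theorem survives for quasiconformal mappings in space. For a conformal mapping $f$ of the disk whose boundary values have bounded variation, that theorem makes two assertions: the boundary values are absolutely continuous, and their derivative is non-zero almost everywhere. The first follows from the subharmonicity of $|f'|^p$ for a single exponent $p<1$, and the second from that of $\log|f'|$. We show that every quasiconformal mapping in dimension at least three has a substitute for the former property. This gives the first assertion in full, and it allows us to say exactly how much control of the area is needed for the second.

Both assertions fail for planar quasiconformal mappings, whose boundary values can be singular by the work of Beurling and Ahlfors \cite{BA56}. For $n\geq2$, Gehring \cite{Geh75} proved that a quasiconformal mapping of $\R^{n+1}$ takes null subsets of a hyperplane to sets of zero Hausdorff measure $\Hn$, provided that the image of the hyperplane has locally finite measure. Astala, Bonk and Heinonen \cite{ABH02} developed a corresponding Hardy space theory with exponent $n$. It is essential in these results that the exponent exceeds $1$. Gehring's \emph{inverse absolute continuity problem} asks whether sets of positive measure must go to sets of positive measure. It was answered negatively by Romney \cite{Rom19} for metric space targets, and by Ntalampekos and Romney \cite{NR21} for mappings of $\R^3$. Thus the subharmonicity of $\log|f'|$ has no general counterpart in space.

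We now fix the terminology. An embedding $f$ of a domain of $\R^{n+1}$ into $\R^{n+1}$ is \emph{$K$-quasiconformal} if $f\in W^{1,n+1}_{\loc}$ and $\|Df\|^{n+1}\leq KJ_f$ almost everywhere. Write $\HS=\R^n\times(0,\infty)$, and let $W_z=B(z,t/2)$ for $z=(x,t)\in\HS$. If $f$ is quasiconformal in $\HS$, its \emph{averaged derivative} is
\begin{equation}\label{equ:af_qc}
a_f(z)=\bigl(|f(W_z)|/|W_z|\bigr)^{1/(n+1)}.
\end{equation}
This is a version of the substitute for $|f'|$ introduced by Astala and Gehring \cite{AG85}; see also \cite{BKR98}. The \emph{boundary function} $f^\flat(x)=\lim_{t\to0}f(x,t)$ exists for almost every $x\in\R^n$; see \cite{ABH02}.

A homeomorphism $f$ of $\R^n$ onto a metric space $(X,d)$ is \emph{$\eta$-quasisymmetric}, where $\eta$ is a homeomorphism of $[0,\infty)$, if $|x-y|\leq s|x-y'|$ implies $d(f(x),f(y))\leq\eta(s)\,d(f(x),f(y'))$. For such a mapping we put
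\begin{equation}\label{equ:af_qs}
a_f(x,t)=t^{-1}\diam f(\overline B(x,t)).
\end{equation}
A quasiconformal mapping of $\R^{n+1}$ restricts to a quasisymmetric mapping of $\R^n=\R^n\times\{0\}$, and in that case the two definitions give comparable quantities. Our main result is the following.

\begin{thm}\label{thm:main}
Let $n\geq2$. Let $f$ be either a $K$-quasiconformal mapping of $\HS$ into $\R^{n+1}$ or an $\eta$-quasisymmetric mapping of $\R^n$ onto a metric space. There exist $p\in(0,1)$ and $C\geq1$, depending only on $n$ and on $K$ or $\eta$, such that
\begin{equation}\label{equ:main}
a_f(x,r)^p\leq \frac{C}{|B(x,r)|}\int_{B(x,r)}a_f(y,t)^p\,dy
\end{equation}
for all $x\in\R^n$ and $0<t\leq r$.
\end{thm}

No assumption is made on the image. For a quasisymmetric mapping and $p=1$, inequality \eqref{equ:main} is just the triangle inequality along parallel lines, and it holds also for $n=1$. For $p<1$ it fails for every singular quasisymmetric homeomorphism of $\R$, since the right-hand side then tends to $0$ with $t$.

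The first consequence is the F.\ and M.\ Riesz theorem of the title. Let $a_f^*(x)=\sup\{a_f(y,t):|y-x|\leq t\leq1\}$.

\begin{thm}\label{thm:riesz}
Let $n\geq2$, let $f\colon\HS\to\R^{n+1}$ be quasiconformal, and let $\Omega\subset\R^n$ be open. The following are equivalent.
\begin{enumerate}[\upshape(i)]
\item $f^\flat\in BV_{\loc}(\Omega)$.
\item $\sup_{0<t\leq1}\int_Ea_f(x,t)\,dx<\infty$ for every compact set $E\subset\Omega$.
\item $a_f^*\in L^1_{\loc}(\Omega)$.
\item $f^\flat\in W^{1,1}_{\loc}(\Omega)$.
\end{enumerate}
\end{thm}

The next theorem extends absolute continuity on lines to mappings that need not belong to any Sobolev space. It applies, for instance, to the restriction of a quasiconformal mapping of $\R^3$ to an arbitrary plane.

\begin{thm}\label{thm:lines}
Let $n\geq2$ and let $f\colon\R^n\to X$ be quasisymmetric. For almost every line $\ell$ parallel to a given direction, $f$ is absolutely continuous on every compact segment of $\ell$ whose image is rectifiable.
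\end{thm}

We say that $f\colon\R^n\to X$ is \emph{inversely absolutely continuous} if $\Hn(f(E))=0$ implies $|E|=0$. There is also an analogue of Lavrentiev's theorem. Note that its hypothesis is satisfied by every homeomorphism of $\R$.

\begin{cor}\label{cor:lavrentiev}
Let $n\geq2$ and let $f\colon\R^n\to X$ be quasisymmetric. Suppose that for some $\Lambda$ we have $\length f([x,y])\leq\Lambda\, d(f(x),f(y))$ for all $x,y\in\R^n$. Then $\limsup_{t\to0}a_f(\cdot,t)$ is an $A_\infty$ weight, and $f$ is inversely absolutely continuous.
\end{cor}

We turn to Gehring's problem. The \emph{maximal area density} of $X$ is
$$\Theta(y)=\sup_{0<r\leq1}r^{-n}\Hn(B_X(y,r)),\qquad y\in X.$$
If $\Theta$ is bounded, then inverse absolute continuity follows from Gehring's reverse H\"older argument \cite{Geh73}, as shown by David and Semmes \cite{DS90}. By \cite{Rom19,NR21}, finite area alone is not enough. We locate the dividing line between these two hypotheses.

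\begin{thm}\label{thm:gehring}
Let $n\geq2$ and let $\Phi\colon[0,\infty]\to[3,\infty]$ be non-decreasing and finite on $[0,\infty)$. The following are equivalent.
\begin{enumerate}[\upshape(a)]
\item $\displaystyle\limsup_{t\to\infty}\frac{\log\log\Phi(t)}{\log t}\geq\frac1{n-1}$.
\item Every quasisymmetric mapping $f$ of $\R^n$ onto a metric space $X$ with $\Phi\circ\Theta\in L^1_{\loc}(X,\Hn)$ is inversely absolutely continuous.
\item Statement {\upshape(b)} holds for restrictions to $\R^n$ of Lipschitz quasiconformal mappings of $\R^{n+1}$.
\end{enumerate}
\end{thm}

For surfaces in $\R^3$, local integrability of $\exp\Theta$ is therefore sufficient, while that of $\exp(\Theta^{1-\varepsilon})$ is not. The examples used to prove Theorem \ref{thm:gehring} also show that the dependence of $p$ on $K$ in Theorem \ref{thm:main} cannot be removed.

\begin{cor}\label{cor:sharp}
For each $n\geq2$ and $p\in(0,1)$ there is a quasiconformal mapping of $\R^{n+1}$ that does not satisfy \eqref{equ:main} with any constant $C$.
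\end{cor}

Our exponent is effective, but we have not tried to optimize it.

\begin{question}
At what rate does the best exponent in Theorem \ref{thm:main} tend to $1$ as $K\to\infty$?
\end{question}

Several earlier ideas enter this work. The model for Theorem \ref{thm:main} is the theorem of Stein and Weiss \cite{SW60} that a power below $1$ of the length of a harmonic gradient is subharmonic, and our computation in Lemma \ref{lemma:kato} is of the same type as theirs. Exponents below $1$ and heat extensions have been used for measures with differential constraints by Ayoush, Stolyarov and Wojciechowski \cite{ASW21}, Stolyarov \cite{Sto22}, and Gennaioli and Rindler \cite{GR26}. The principle that a gradient can concentrate only where it has rank one is Alberti's theorem \cite{Alb93}, which Lahti \cite{Lah24} has connected with quasiconformality of $BV$ mappings. The implication (i)$\Rightarrow$(iv) of Theorem \ref{thm:riesz} is in that spirit, although we do not use Alberti's theorem. Buckley and Koskela \cite{BK94} proved Poincar\'e inequalities with $p<1$ assuming a weak reverse H\"older inequality for the gradient; no such assumption is available here. Finally, our counterexamples follow the scheme of \cite{Rom19,NR21}, in which rescaled copies of a basic mapping are composed and stopped according to a random walk. We use a different basic mapping, which works in all dimensions, and a different stopping rule.

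\subsection{Overview of the proof}
The main argument is in Section \ref{sec:submean}. Suppose for simplicity that $f$ is quasisymmetric. Compose $f$ with all $1$-Lipschitz functions on $X$, run the heat flow, and collect the resulting gradients at a point $x$ and time $t^2$. By quasisymmetry, this set of vectors has width comparable to $a_f(x,t)$ in every direction. We measure its size by maximizing a convex function over finite tuples of its elements. The function is chosen so that every maximizing tuple, viewed as a matrix, is far from having rank one. Since mixed partial derivatives commute, such a matrix field cannot change its length without also changing its direction. This yields a subsolution of the heat equation comparable to $a_f^p$ for some $p<1$.

In Section \ref{sec:boundary} we verify that the argument applies to both classes of mappings, and we prove Theorems \ref{thm:main}--\ref{thm:lines} and Corollary \ref{cor:lavrentiev}. Section \ref{sec:iac} contains the proofs of Theorem \ref{thm:gehring} and Corollary \ref{cor:sharp}.

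From now on $n\geq2$. Balls are open unless written with a bar, and $\lambda B$ is the ball or cube concentric with $B$ and $\lambda$ times as large. We write $a\lesssim b$ if $a\leq Cb$ with $C$ depending only on the data of the statement being proved, and $a\simeq b$ if $a\lesssim b\lesssim a$.

\section{A sub-mean value inequality}\label{sec:submean}

We isolate the two properties of $ta_f(x,t)$ that are needed. A path in $\R^n$ \emph{leaves} $B(x,r)$ if it starts at $x$ and contains a point outside $B(x,r)$. A continuous function $\delta\colon\HS\to(0,\infty)$ is a \emph{gauge} with constant $A\geq1$ if the following hold.
\begin{enumerate}
\item[(G1)] $\delta(x,t)\leq A\delta(y,s)$ whenever $|x-y|\leq t$ and $t/2\leq s\leq2t$.
\item[(G2)] If a path leaves $B(x,r)$ and is covered by finitely many balls $B(x_i,t_i)$ with $t_i\leq r$, then $\delta(x,r)\leq A\sum_i\delta(x_i,t_i)$.
\end{enumerate}

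\begin{prop}\label{prop:gauge}
Let $\delta$ be a gauge with constant $A$, and let $\rho(x,t)=\delta(x,t)/t$. There exist $p\in(0,1)$ and $C$, depending only on $n$ and $A$, such that
$$\rho(x,r)^p\leq \frac{C}{|B(x,r)|}\int_{B(x,r)}\rho(y,t)^p\,dy$$
for all $x\in\R^n$ and $0<t\leq r$.
\end{prop}

The rest of the section is devoted to the proof. Iterating (G1) gives $\delta(x,t)\simeq\delta(y,s)$ whenever $s\simeq t$ and $|x-y|\lesssim t$. Condition (G2) is similarly insensitive to constants.

\begin{lemm}\label{lemma:flexible}
Let $\lambda\geq1$. If a path leaves $B(x,r/\lambda)$ and is covered by finitely many balls $B(x_i,t_i)$ with $t_i\leq\lambda r$, then $\delta(x,r)\leq C(A,\lambda)\sum_i\delta(x_i,t_i)$.
\end{lemm}

\begin{proof}
Stop the path when it first reaches $\partial B(x,r/\lambda)$, and discard the balls that miss it. If a remaining ball has radius greater than $r/\lambda$, its term alone suffices by (G1). Otherwise apply (G2) with radius $r/\lambda$, and then (G1).
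\end{proof}

Translations and dilations preserve the class of gauges with constant $A$. We may thus assume that $r=\sqrt n$ and that $x$ is the center of $Q=[0,1]^n$. By (G1), it then suffices to prove that
\begin{equation}\label{equ:goal}
\int_Q\rho(y,1)^p\,dy\lesssim\int_Q\rho(y,t)^p\,dy,\qquad 0<t<1.
\end{equation}

\subsection{A family of gradient fields}
Let $P\colon\R^n\to Q$ be the $1$-Lipschitz folding map $P(x)=(\dist(x_i,2\Z))_{i=1}^n$. We replace $\delta$ by the function
$$\omega(x,t)=\min\{\delta(Px,s):\min(t,1)\leq s\leq1\},$$
which is positive, bounded, and $2\Z^n$-periodic in $x$. For $t\leq1$ we have $\omega(x,t)\leq\delta(Px,t)$, with equality at $t=1$. By (G1),
\begin{equation}\label{equ:omega}
\omega(x,2t)\leq A\omega(x,t),\qquad\text{and}\qquad \omega(x,t)\simeq\omega(y,t)\ \text{ if }|x-y|\leq3t\leq3.
\end{equation}

Let $\mathcal U$ be the set of Borel functions $u\colon\R^n\to\R$ such that $|u(y)-u(y')|\leq\omega(x,t)$ whenever $y,y'\in B(x,t)$. Let $G_s(x)=(4\pi s)^{-n/2}e^{-|x|^2/4s}$, and consider the vector fields
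$$V(x,s)=\nabla(G_s*u)(x),\qquad u\in\mathcal U.$$
The functions in $\mathcal U$ have uniformly bounded oscillation. Hence these fields have compact closure $\mathcal V$ in $C^\infty(\R^n\times(0,\infty))$. The set $\mathcal V$ is invariant under translations by $2\Z^n$. Each $V\in\mathcal V$ satisfies $\partial_sV=\Delta V$ and has a symmetric spatial derivative.

\begin{lemm}\label{lemma:round}
There are $C_0\geq1$ and $\kappa\in(0,1)$, depending only on $n$ and $A$, with the following property. Put $R(x,s)=C_0\,\omega(x,\sqrt s)/\sqrt s$. For all $x\in\R^n$, $0<s\leq1$, and unit vectors $v$,
$$\max_{V\in\mathcal V}|V(x,s)|\leq R(x,s)\qquad\text{and}\qquad\max_{V\in\mathcal V}v\cdot V(x,s)\geq\kappa R(x,s).$$
\end{lemm}

\begin{proof}
Write $s=t^2$. For $u\in\mathcal U$ we have
\begin{equation}\label{equ:gradient}
\nabla(G_s*u)(x)=\int_{\R^n}(u(y)-u(x))\,\frac{y-x}{2s}\,G_s(x-y)\,dy.
\end{equation}
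By \eqref{equ:omega}, $|u(y)-u(x)|\leq A^k\omega(x,t)$ on $B(x,2^kt)$. The decay of the Gaussian now gives the upper bound.

For the lower bound, let $E=\{y:(y-x)\cdot v\leq0\}$. Set $u=0$ on $E$. For $y\notin E$, let $u(y)$ be the infimum of $\sum_i\omega(x_i,t_i)$ over all finite families of balls $B(x_i,t_i)$ that cover some path from $y$ to $E$. This function is upper semicontinuous off $E$. Adding one segment to a path and one ball to its cover shows that $u\in\mathcal U$. We claim that
\begin{equation}\label{equ:u_large}
u(y)\gtrsim\omega(y,t)\qquad\text{for }y\in B(x+2tv,t).
\end{equation}
Since $u\geq0$ and $u=0$ on $E$, the $v$-component of the integrand in \eqref{equ:gradient} is non-negative. Thus \eqref{equ:u_large} and \eqref{equ:omega} give $v\cdot\nabla(G_s*u)(x)\gtrsim\omega(x,t)/t$, as required.

To prove \eqref{equ:u_large}, take a covered path from $y$ to $E$. Let $\gamma$ be its initial part up to $\partial B(y,t)$, and keep only the balls that meet $\gamma$. Write $\omega(x_i,t_i)=\delta(Px_i,s_i)$ with $\min(t_i,1)\leq s_i\leq1$. If some $s_i\geq t$, then $|Px_i-Py|\leq\max(2,\sqrt n)s_i$, and so
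$$\omega(x_i,t_i)\simeq\delta(Py,s_i)\geq\omega(y,t).$$
Otherwise $t_i\leq s_i<t$ for all $i$, and the balls $B(Px_i,s_i)$ cover $P\circ\gamma$. Some coordinate of $\gamma$ covers an interval of length $t/\sqrt n$, and folding shortens this interval by at most one half. Hence $P\circ\gamma$ leaves $B(Py,t/(4\sqrt n))$. Lemma \ref{lemma:flexible} gives $\sum_i\omega(x_i,t_i)\gtrsim\delta(Py,t)\geq\omega(y,t)$.
\end{proof}

\subsection{A subsolution of the heat equation}
Choose unit vectors $v_1,\dots,v_m$ such that every unit vector is within $\kappa/4$ of one of them, where $m$ depends only on $n$ and $\kappa$. Put
$$\varepsilon=\frac{\kappa}{2\sqrt m},\qquad\theta=\frac{\kappa}{4\sqrt m},\qquad p=1-\frac{\varepsilon^2\theta^2}{12m}.$$
For an $m\times n$ matrix $M$ with rows $M_j$ and Hilbert--Schmidt norm $|M|$, define
$$\psi(M)=\sum_{j=1}^mv_j\cdot M_j+\varepsilon|M|.$$
This function is $2\sqrt m$-Lipschitz. Regard the elements of $\mathcal V^m$ as matrix fields, and let
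$$\Psi(x,s)=\max_{M\in\mathcal V^m}\psi(M(x,s)).$$
Then $\Psi$ is continuous and $2\Z^n$-periodic in $x$. By Lemma \ref{lemma:round}, $\Psi\simeq R$ for $0<s\leq1$.

\begin{lemm}\label{lemma:kato}
Suppose that $M\in\mathcal V^m$ attains the maximum defining $\Psi(x,s)$, where $0<s\leq1$. Then $\psi(M)$ is positive and smooth near $(x,s)$, and
$$(\Delta-\partial_s)\,\psi(M)^p\geq0\qquad\text{at }(x,s).$$
\end{lemm}

\begin{proof}
All quantities are evaluated at $(x,s)$. Let $h_j=\max_{V\in\mathcal V}v_j\cdot V\geq\kappa R$. The rows of a competitor can be chosen independently, so $\psi(M)\geq\sum_jh_j$. Therefore
$$\sum_j(h_j-v_j\cdot M_j)\leq\varepsilon|M|\leq\varepsilon\sqrt m\,R=\kappa R/2.$$
Each term on the left is non-negative, so $v_j\cdot M_j\geq\kappa R/2$ for every $j$. In particular, $\psi(M)\geq\varepsilon|M|>0$. Given a unit vector $e$, choose $j$ with $|e-v_j|\leq\kappa/4$. Then
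\begin{equation}\label{equ:rank}
|Me|\geq e\cdot M_j\geq\kappa R/4\geq\theta|M|.
\end{equation}

Choose orthonormal coordinates in which $\nabla|M|=\xi e_1$ for some $\xi\geq0$, and decompose
$$\partial_aM=(\partial_a|M|)\frac M{|M|}+N_a,\qquad a=1,\dots,n.$$
Each $N_a$ is orthogonal to $M$, so $|\nabla M|^2=\xi^2+|N|^2$, where $|N|^2=\sum_a|N_a|^2$. We now use the assumption $n\geq2$. The rows of $M$ have symmetric derivatives, so $(\partial_1M)e_2=(\partial_2M)e_1$. That is,
$$\xi\,\frac{Me_2}{|M|}=N_2e_1-N_1e_2.$$
By \eqref{equ:rank}, $\theta^2\xi^2\leq2|N|^2$. Consequently,
$$|\nabla\psi(M)|^2\leq4m|\nabla M|^2\leq12m\,\theta^{-2}|N|^2.$$
On the other hand, $M$ solves the heat equation, and so
$$(\Delta-\partial_s)\psi(M)=\varepsilon(\Delta-\partial_s)|M|=\varepsilon|N|^2/|M|.$$
Writing $\psi$ for $\psi(M)$, we obtain $\psi\,(\Delta-\partial_s)\psi\geq\varepsilon^2|N|^2\geq(1-p)|\nabla\psi|^2$. The lemma follows from the identity
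\[
(\Delta-\partial_s)\psi^p=p\psi^{p-2}\bigl(\psi\,(\Delta-\partial_s)\psi-(1-p)|\nabla\psi|^2\bigr).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:gauge}}
Fix $0<t<1$, and let $g$ be the periodic solution of the heat equation for $s\geq t^2$ with $g(\cdot,t^2)=\Psi(\cdot,t^2)^p$. We claim that $\Psi^p\leq g$ on $\R^n\times[t^2,1]$.

If not, then for some $\beta>0$ the function $\Psi^p-g-\beta s$ has a positive maximum on this set, attained at a point $(x,s)$ with $s>t^2$. Let $M$ be a maximizer for $\Psi(x,s)$. Since $\psi(M)\leq\Psi$, with equality at $(x,s)$, the function $\psi(M)^p-g-\beta s$ has a local maximum there relative to $\R^n\times[t^2,1]$. Its Laplacian is non-positive and its time derivative is non-negative at that point. Thus $(\Delta-\partial_s)\psi(M)^p\leq-\beta$, contrary to Lemma \ref{lemma:kato}.

The heat flow preserves integrals over a period, so
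$$\int_{[0,2]^n}\Psi(y,1)^p\,dy\leq\int_{[0,2]^n}\Psi(y,t^2)^p\,dy.$$
Since $\Psi(y,1)\simeq\rho(Py,1)$ and $\Psi(y,t^2)\lesssim\rho(Py,t)$, this proves \eqref{equ:goal}. \qed

\section{Boundary values and absolute continuity}\label{sec:boundary}

\subsection{Proof of Theorem \ref{thm:main}}
By Proposition \ref{prop:gauge}, it suffices to prove the following.

\begin{lemm}\label{lemma:are_gauges}
For $f$ as in Theorem \ref{thm:main}, the function $\delta(x,t)=ta_f(x,t)$ is a gauge, with constant depending only on $n$ and on $K$ or $\eta$.
\end{lemm}

In the quasiconformal case we use the standard facts below. Modulus means $(n+1)$-modulus of path families.
\begin{enumerate}
\item[(Q1)] The mapping $f$ is quasisymmetric on each ball $W_z$, with a distortion function depending only on $n$ and $K$ \cite[Theorem 11.14]{Hei01}. Hence $\diam f(W_z)\simeq\delta(z)$, and $f(W_z)\supset B(f(z),c_0\delta(z))$ for some $c_0=c_0(n,K)>0$.
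\item[(Q2)] If the image under $f$ of each path in a family crosses a fixed ring $\{r_1<|w-w_0|<r_2\}$, then the family has modulus at most $C(n,K)(\log(r_2/r_1))^{-n}$ \cite{Vai71}.
\item[(Q3)] If $E,F\subset\HS$ are disjoint continua with $\dist(E,F)\leq\lambda\min(\diam E,\diam F)$, then the paths joining them in $\HS$ have modulus at least $c(n,\lambda)>0$. This is the Loewner property of a half-space; see \cite{Hei01,Vuo88}.
\end{enumerate}
We also use a consequence of the unicoherence of $\HS$ \cite{Kur68}: if $G\subset\HS$ is a domain, then the boundary of each component of $\HS\setminus G$ is a connected subset of $\partial G$. Boundaries here are relative to $\HS$.

\begin{proof}[Proof of Lemma \ref{lemma:are_gauges}]
Suppose first that $f$ is quasisymmetric. Then (G1) is immediate. If the balls $B(x_i,t_i)$ cover a path from $x$ to a point $y\notin B(x,r)$, then
$$\delta(x,r)\leq2\eta(1)\,d(f(x),f(y))\leq2\eta(1)\sum_i\delta(x_i,t_i),$$
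which is (G2).

Now let $f$ be quasiconformal in $\HS$. Condition (G1) follows by applying (Q1) along a bounded chain of overlapping balls $W_z$. For (G2), let $\gamma\subset\overline B(x,r)$ join $x$ to $\partial B(x,r)$ and be covered by balls $B(x_i,t_i)$, $i\geq1$, with $t_i\leq r$. Put $z_i=(x_i,t_i)$, $z_0=(x,2r)$, and $S=\sum_{i\geq1}\delta(z_i)$. We must show that $S\gtrsim\delta(z_0)$. Let $h=\frac12\min_it_i$ and $\Gamma=\gamma\times\{h\}$.

We first record a separation property of the kind introduced in \cite{BK95}. There is $\Lambda=\Lambda(n,K)$ such that, if a path $\sigma$ in $\HS$ joins a point $(y,h)$ with $y\in B(x_i,t_i)$ to $W_{z_0}$, then $f\circ\sigma$ meets the ball
$$D_i=\overline B(f(z_i),\Lambda\delta(z_i)).$$
Indeed, $\sigma$ has a subpath of diameter at least $t_i/2$ in $\overline B((y,h),t_i/2)$. If this subpath meets $\overline B(z_i,t_i/4)$, we use (Q1). Otherwise, by (Q3), the paths joining these two sets have modulus bounded below. If $f\circ\sigma$ avoids $D_i$, this contradicts (Q1) and (Q2) once $\Lambda$ is large.

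Let $D=\bigcup_iD_i$ and $R=c_0\delta(z_0)$. We may assume that $2\Lambda S<R/4$. Then some sphere $\Sigma$ centered at $f(z_0)$, with radius in $(R/2,R)$, avoids $D$. Let $G$ be the component of $\HS\setminus f^{-1}(D)$ that contains $f^{-1}(\Sigma)\subset W_{z_0}$. The separation property shows that $\Gamma\cap G=\emptyset$. Let $Y$ be the boundary of the component of $\HS\setminus G$ that contains $\Gamma$. Then $f(Y)$ is a connected subset of $D$, so $\diam f(Y)\leq2\Lambda S$. Moreover, every path from $\Gamma$ to $f^{-1}(\Sigma)$ meets $Y$.

Fix $w\in f(Y)$ and a closed hemisphere $\Sigma'\subset\Sigma$ at distance at least $R/2$ from $w$. By (Q1), $\diam f^{-1}(\Sigma')\gtrsim r$. By (Q3), the paths joining $\Gamma$ to $f^{-1}(\Sigma')$ have modulus bounded below. Their images cross the ring with center $w$ and radii $2\Lambda S$ and $R/2$. Hence (Q2) gives $S\gtrsim R$.
\end{proof}

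\subsection{Proof of Theorem \ref{thm:riesz}}
An exponent below $1$ gives access to the maximal theorem.

\begin{lemm}\label{lemma:maximal}
Let $\rho$ and $p$ be as in Proposition \ref{prop:gauge}, and let $q>p$. For every ball $B$ of radius $r$,
$$\int_B\sup_{0<t\leq r}\rho(x,t)^q\,dx\leq C(n,A,q)\liminf_{t\to0}\int_{2B}\rho(x,t)^q\,dx.$$
In particular, this holds for $q=1$.
\end{lemm}

\begin{proof}
For $x\in B$, Proposition \ref{prop:gauge} bounds $\sup_{t_0\leq t\leq r}\rho(x,t)^p$ by a multiple of the Hardy--Littlewood maximal function of $\chi_{2B}\,\rho(\cdot,t_0)^p$ at $x$. Apply the maximal theorem in $L^{q/p}$ and let $t_0\to0$.
\end{proof}

Lemma \ref{lemma:maximal} and (G1) give (ii)$\Rightarrow$(iii), and (iv)$\Rightarrow$(i) is trivial. The other two implications are routine; compare \cite{ABH02}.

Assume (iii). Summing (Q1) along a vertical segment gives $|f(x,t)-f^\flat(x)|\lesssim ta_f^*(x)$ for almost every $x$ and all $t\leq1$. Let $f_t$ be the convolution of $f(\cdot,t)$ with a standard mollifier supported in $B(0,t/4)$. By (Q1), $|f_t-f(\cdot,t)|\lesssim ta_f^*$ and $|Df_t|\lesssim a_f^*$. Thus $f_t\to f^\flat$ in $L^1_{\loc}(\Omega)$, and the derivatives are dominated by a fixed locally integrable function. This proves (iv).

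To prove (i)$\Rightarrow$(ii), we show that for $B=B(x,t/4)$ and every $w\in\R^{n+1}$,
\begin{equation}\label{equ:oscillation}
\delta(x,t)\lesssim\avg B|f^\flat(y)-w|\,dy.
\end{equation}
Write $\delta=\delta(x,t)$. By (Q1), there is $c=c(n,K)>0$ such that $\{y\in B:|f(y,t)-w|<c\delta\}$ has diameter at most $t/16$, and hence measure at most $|B|/4$. Suppose that $|f^\flat-w|<\varepsilon\delta$ on at least half of $B$, where $\varepsilon<c$. Then, for all $y$ in a set $E$ with $|E|\geq|B|/4$, the image of $\{y\}\times(0,t]$ crosses the ring with center $w$ and radii $\varepsilon\delta$ and $c\delta$. These segments have modulus $|E|/t^n\gtrsim1$, so (Q2) forces $\varepsilon\gtrsim1$. This proves \eqref{equ:oscillation}.

If (i) holds and $\overline B\subset\Omega$, then \eqref{equ:oscillation} and the Poincar\'e inequality give $a_f(x,t)\lesssim t^{-n}|Df^\flat|(B)$. Integrating in $x$ gives the bound in (ii) for small $t$. For the remaining $t$ it holds by continuity. \qed

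\subsection{Proofs of Theorem \ref{thm:lines} and Corollary \ref{cor:lavrentiev}}
In Theorem \ref{thm:lines} we have no information about the lines with non-rectifiable image. The next lemma allows us to discard them.

\begin{lemm}\label{lemma:stopping}
Let $\delta=t\rho$ be a gauge, and let $\tau\colon\R^n\to[0,\infty)$ be $1$-Lipschitz. Put $\widehat\rho(x,t)=\rho(x,t+\tau(x))$. Then $\widehat\delta=t\widehat\rho$ is a gauge.
\end{lemm}

\begin{proof}
Condition (G1) is clear. Let $\gamma\subset\overline B(x,r)$ join $x$ to $\partial B(x,r)$, and let it be covered by balls $B_i=B(x_i,t_i)$ that meet it, with $t_i\leq r$. If $\tau(x)\geq4r$, then $\widehat\rho(x_i,t_i)\simeq\widehat\rho(x,r)$ for all $i$, and (G2) follows from $\sum_i2t_i\geq r$.

Assume that $\tau(x)<4r$, so that $\widehat\delta(x,r)\simeq\delta(x,r)$ and $\tau<5r$ on $\gamma$. Call $B_i$ \emph{large} if $t_i\geq\tau(x_i)/20$. For a large ball, $\widehat\delta(x_i,t_i)\simeq\delta(x_i,4t_i)$. Let $E$ be the set of points of $\gamma$ that lie in no $4B_i$ with $B_i$ large. On $E$ we have $\tau\geq19\min_it_i>0$.

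For $y\in E$, put $D_y=B(y,\tau(y)/10)$. If a large ball $B_i$ met $D_y$, we would have $\tau(y)\leq21t_i+\tau(y)/10$, and hence $y\in4B_i$. So no ball $B_i$ that meets $D_y$ is large. It follows that each such ball has $t_i<\tau(y)/10$, lies in $3D_y$, and satisfies $\widehat\rho(x_i,t_i)\simeq\rho(y,\tau(y))$. Since $\gamma$ is not contained in $D_y$, the diameters of these balls sum to at least $\tau(y)/10$. Therefore
$$\sum_{B_i\subset3D_y}\widehat\delta(x_i,t_i)\gtrsim\delta(y,\tau(y)).$$
Choose finitely many $y_j\in E$ such that the balls $3D_{y_j}$ are disjoint and the balls $15D_{y_j}$ cover $E$. The latter, together with the balls $4B_i$ for $B_i$ large, cover $\gamma$ and have radii at most $8r$. Lemma \ref{lemma:flexible} applied to this cover gives $\delta(x,r)\lesssim\sum_i\widehat\delta(x_i,t_i)$.
\end{proof}

Quasisymmetry gives $ta_f(x,t)\lesssim d(f(x),f(x+te_1))$. Writing $x=(s,y)\in\R\times\R^{n-1}$ and integrating in $s$, we obtain
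\begin{equation}\label{equ:length}
\int_a^ba_f((s,y),t)\,ds\lesssim\length f([a,b+t]\times\{y\}).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:lines}]
Take the direction to be $e_1$. Fix a compact interval $I$ with rational endpoints and an integer $\Lambda$. Let
$$F=\{y\in\R^{n-1}:\length f(I\times\{y\})\leq\Lambda\}.$$
This set is closed, and we may assume that it is non-empty. We show that for almost every $y\in F$ the path $f(\cdot,y)$ is locally absolutely continuous in the interior of $I$. This suffices, since there are countably many pairs $(I,\Lambda)$, and a rectifiable path that is locally absolutely continuous away from its endpoints is absolutely continuous.

Apply Lemma \ref{lemma:stopping} with $\rho=a_f$ and $\tau(s,y)=\dist(y,F)$. Let $B$ be a ball of radius $r$ with center $(s_0,y_0)$, where $y_0\in F$ and $[s_0-5r,s_0+5r]\subset I$. For $(s,y)\in2B$ and $t\leq r$, put $t'=t+\dist(y,F)\leq3r$ and let $y'\in F$ be nearest to $y$. Then $\widehat\rho((s,y),t)\simeq a_f((s,y'),t')$. By \eqref{equ:length},
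$$\int_{2B}\widehat\rho(x,t)\,dx\lesssim\Lambda r^{n-1}.$$
By Lemma \ref{lemma:maximal}, the function $g=\sup_{t\leq r}\widehat\rho(\cdot,t)$ is integrable over $B$, and hence over almost every chord of $B$ parallel to $e_1$. On $\R\times F$ we have $\widehat\rho=a_f$. Thus, for $y\in F$ and $0<s_2-s_1\leq r$,
$$d(f(s_1,y),f(s_2,y))\leq(s_2-s_1)\inf_{s_1\leq s\leq s_2}g(s,y)\leq\int_{s_1}^{s_2}g(s,y)\,ds.$$
Countably many such balls cover $(\operatorname{int}I)\times F$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lavrentiev}]
Let $g=\limsup_{t\to0}a_f(\cdot,t)$ and $B=B(x,r)$. By \eqref{equ:length} and the hypothesis, $\int_{2B}a_f(y,t)\,dy\lesssim|B|a_f(x,r)$ for $t\leq r$. Lemma \ref{lemma:maximal} gives the same bound for $\int_B\sup_{t\leq r}a_f(y,t)\,dy$. We may therefore apply the reverse Fatou lemma in \eqref{equ:main}, and we obtain
$$\avg Bg\lesssim a_f(x,r)\lesssim\Bigl(\avg Bg^p\Bigr)^{1/p}.$$
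By Gehring's lemma \cite{Geh73}, $g$ is an $A_\infty$ weight. In particular, it is positive almost everywhere. The first inequality then gives $\liminf_{r\to0}a_f(x,r)>0$ for almost every $x$. By quasisymmetry, almost all of $\R^n$ is covered by countably many sets on whose images $f^{-1}$ is Lipschitz. Hence $f$ is inversely absolutely continuous.
\end{proof}

\section{Inverse absolute continuity}\label{sec:iac}

In this section we prove Theorem \ref{thm:gehring} and Corollary \ref{cor:sharp}. They follow from two complementary statements. For a homeomorphism $f\colon\R^n\to X$ and a Borel set $E\subset\R^n$, write $\nu(E)=\Hn(f(E))$.

\begin{prop}\label{prop:positive}
Let $\Phi$ be as in Theorem \ref{thm:gehring}. Let $f\colon\R^n\to X$ be quasisymmetric and satisfy \eqref{equ:main} with some $p\in(0,1)$ and some $C$. If $\Phi\circ\Theta\in L^1_{\loc}(X,\Hn)$ and $f$ is not inversely absolutely continuous, then
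$$\log\Phi(t)=O\bigl(t^{p/(n-p)}\log t\bigr)\qquad\text{as }t\to\infty.$$
\end{prop}

\begin{prop}\label{prop:negative}
Let $0<\alpha<1/(n-1)$ and $0<\varepsilon<1$. There exist a Lipschitz quasiconformal mapping $f$ of $\R^{n+1}$ and a Borel set $Z\subset[0,1]^n$ such that $|Z|>1-\varepsilon$, $\Hn(f(Z))=0$, and $\exp(\Theta^\alpha)$ is locally integrable on $X=f(\R^n)$.
\end{prop}

Indeed, $p/(n-p)<1/(n-1)$ when $p<1$. So Theorem \ref{thm:main} and Proposition \ref{prop:positive} give (a)$\Rightarrow$(b). The implication (b)$\Rightarrow$(c) is trivial. If (a) fails, then $\Phi(t)\leq C\exp(t^\alpha)$ for some $0<\alpha<1/(n-1)$, and Proposition \ref{prop:negative} shows that (c) fails. Finally, given $p<1$, the mapping of Proposition \ref{prop:negative} with $\alpha>p/(n-p)$ cannot satisfy \eqref{equ:main}, by Proposition \ref{prop:positive}. This is Corollary \ref{cor:sharp}.

\subsection{Proof of Proposition \ref{prop:positive}}
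Constants in this proof may depend on $f$ and $\Phi$. We may assume that $\Phi(t)\to\infty$. Since $\Phi\geq3$, the measure $\nu$ is locally finite. For a cube $Q$ of side $\ell(Q)$, put $\rho(Q)=\diam f(Q)/\ell(Q)$. We have the classical estimate
\begin{equation}\label{equ:mass}
\nu(Q)\gtrsim(\diam f(Q))^n=\rho(Q)^n|Q|.
\end{equation}
To see this, let $F_i^\pm$ be the pairs of opposite faces of the closed cube $\frac12\overline Q$. By quasisymmetry, $d_i=\dist(f(F_i^-),f(F_i^+))\gtrsim\diam f(Q)$. The map $y\mapsto(\dist(y,f(F_i^-)))_{i=1}^n$ is $\sqrt n$-Lipschitz, and by the Poincar\'e--Miranda theorem the image of $f(Q)$ under it contains $\prod_i[0,d_i]$.

Let $g^n$ be the density of the absolutely continuous part of $\nu$. By \eqref{equ:mass},
$$a_f(y,t)^p\lesssim\bigl(\nu(B(y,t))/|B(y,t)|\bigr)^{p/n}.$$
As $t\to0$, the right-hand side converges almost everywhere to $g^p$ and stays locally bounded in $L^{n/p}$. It therefore converges in $L^1_{\loc}$. Applying \eqref{equ:main} to the ball inscribed in $Q$, we find $c>0$ such that, for every cube $Q$,
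\begin{equation}\label{equ:poincare}
\int_Qg^p\geq3c^p\rho(Q)^p|Q|.
\end{equation}

Let $T$ be large, and call $Q$ \emph{good} if $\nu(Q)\leq T\rho(Q)^n|Q|$. Put $\Lambda=(T/c^p)^{1/(n-p)}$. For a good cube, each of the sets $\{g<c\rho(Q)\}$ and $\{g>\Lambda\rho(Q)\}$ contributes at most $c^p\rho(Q)^p|Q|$ to the integral in \eqref{equ:poincare}. Hence
\begin{equation}\label{equ:good}
|\{x\in Q:c\rho(Q)\leq g(x)\leq\Lambda\rho(Q)\}|\geq(c/\Lambda)^p|Q|\gtrsim T^{-p/(n-p)}|Q|.
\end{equation}

Since $f$ is not inversely absolutely continuous, $g$ vanishes on a set of positive measure. Choose a half-open dyadic cube $Q_0$ with $\diam f(Q_0)\leq1/2$ such that $Z=Q_0\cap\{g=0\}$ has positive measure. Fix $k_0$ with $2^{-k_0}<\rho(Q_0)$. For $k\geq k_0$, let $\mathcal G_k$ consist of the maximal dyadic cubes $Q\subset Q_0$ with $\rho(Q)\leq2^{-k}$. By maximality and quasisymmetry, $\rho(Q)\simeq2^{-k}$ for these cubes. By \eqref{equ:mass} and the differentiation theorem, they cover almost all of $Z$.

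If $Q\subset Q_0$ is not good, then $\Theta\geq2^{-n}T$ on $f(Q)$, as one sees by using balls of radius $2\diam f(Q)$. By \eqref{equ:mass}, the cubes of $\mathcal G_k$ that are not good therefore have total measure at most
$$\frac{C2^{nk}}{\Phi(2^{-n}T)}\int_{f(Q_0)}\Phi\circ\Theta\,d\Hn.$$
For large $T$, this is less than $|Z|/2$ whenever $k\leq k(T)=\lfloor(2n)^{-1}\log\Phi(2^{-n}T)\rfloor$. Summing \eqref{equ:good} over the good cubes gives, for some $c'>0$,
$$|\{x\in Q_0:c'2^{-k}\leq g(x)\leq\Lambda2^{-k}\}|\gtrsim T^{-p/(n-p)}|Z|,\qquad k_0\leq k\leq k(T).$$
Each point lies in $O(\log T)$ of these sets. Summing over $k$ yields $k(T)=O(T^{p/(n-p)}\log T)$, which is the assertion. \qed

\subsection{The basic mapping}
We begin the proof of Proposition \ref{prop:negative}. From now on, cubes in $\R^n$ are half-open and $Q_0=[0,1)^n$. The \emph{box} over a cube $Q$ is $\widehat Q=\overline Q\times[-\ell(Q)/2,\ell(Q)/2]$.

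\begin{lemm}\label{lemma:block}
For each integer $m\geq1$ there is $L=L(m,n)$ with the following property. For every $\sigma>0$ there exist an $L$-bi-Lipschitz homeomorphism $F$ of $\R^{n+1}$, equal to the identity outside $\widehat Q_0$, a partition of $Q_0$ into equal cubes, and two families $\mathcal C,\mathcal E$ of these cubes, such that
\begin{enumerate}[\upshape(i)]
\item $F|\widehat Q$ is a similarity with ratio $1/2$ if $Q\in\mathcal C$, and with ratio $2^m$ if $Q\in\mathcal E$,
\item $3Q\subset Q_0$ for all $Q\in\mathcal C\cup\mathcal E$, and
\item $|\bigcup\mathcal E|\leq n2^{-m}$ and $|Q_0\setminus\bigcup(\mathcal C\cup\mathcal E)|\leq\sigma$.
\end{enumerate}
\end{lemm}

\begin{proof}
We use the lamination step familiar from convex integration. Suppose that a homeomorphism $F$ is affine on a bounded open set $U$, with linear part $A$ and $\det A>0$. Let $b\in\R^{n+1}$ and $1\leq i\leq n+1$. Let $\tau$ be a periodic piecewise linear function such that $\det(A+\lambda\,b\otimes e_i)>0$ for each slope $\lambda$ of $\tau$. Given an open set $U'\Subset U$, take $\chi\in C_c^\infty(U)$ with $0\leq\chi\leq1$ and $\chi=1$ on $U'$. Put
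$$G(z)=z+N^{-1}\chi(z)\,\tau(Nz_i)\,A^{-1}b.$$
Then $DG=I+\chi\tau'A^{-1}b\otimes e_i+O(1/N)$. For large $N$, this matrix is bounded and its determinant is bounded below by a positive constant, in terms of $A,b,\tau$ only. The same bounds hold after mollifying $\tau$, in which case $G$ is a proper local diffeomorphism of $\R^{n+1}$ and hence a diffeomorphism. Passing to the limit, we see that $G$ is a bi-Lipschitz homeomorphism with constant depending only on $A,b,\tau$. It preserves $U$. Thus $U'$ is divided by hyperplanes into finitely many layers on which $F\circ G$ is affine, with linear parts $A+\lambda\,b\otimes e_i$.

We keep track only of the layers that meet $\R^n\times\{0\}$. At the cost of losing an arbitrarily small measure of this hyperplane, we obtain two operations.
\begin{itemize}
\item For $i\leq n$, we can split the $i$-th column of $A$ into two vectors of which it is a convex combination, provided that both determinants are positive. As $N\to\infty$, the two values occupy the corresponding proportions of the hyperplane.
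\item We can replace the last column of $A$ by any vector that keeps the determinant positive. For this take $i=n+1$, and let $\tau$ have slope $1$ near $0$ and a sufficiently small negative slope on the rest of its period.
\end{itemize}

Start with the identity on the interior of $\widehat Q_0$. For $i=1,\dots,n$ in turn, split the $i$-th column $e_i$ on every piece into $e_i/2$ and $2^me_i$. The second value has proportion $1/(2^{m+1}-1)<2^{-m}$. Hence the pieces on which some column has length $2^m$ meet $Q_0$ in measure less than $n2^{-m}$.

On each of these pieces, treat the columns of length $1/2$ one at a time. First replace the last column by the positively oriented unit normal $\mathbf n$ to the first $n$ columns. Then split the short column $A_i$ into
$$A_i\pm(4^m-1/4)^{1/2}\,\mathbf n.$$
This does not change the determinant. The first $n$ columns remain orthogonal, and the $i$-th now has length $2^m$.

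On every piece, the first $n$ columns are now orthogonal and have a common length $\lambda\in\{1/2,2^m\}$. Replace the last column by $\lambda$ times their positively oriented unit normal. The mapping is then a similarity on every piece.

We have used at most $3n+1$ rounds of operations, with data from a finite list depending only on $m$ and $n$. So the bi-Lipschitz constant depends only on $m$ and $n$. We can arrange that the final open pieces cover all but $\sigma/2$ of $Q_0$. Take a sufficiently fine partition, and select the cubes $Q$ for which $3Q\subset Q_0$ and $\widehat Q$ lies in one piece.
\end{proof}

\subsection{The composition scheme}
Since $(n-1)\alpha<1$, we can fix $\kappa\in(0,1)$ and $\beta>1$, and then $m$, so that
\begin{equation}\label{equ:parameters}
\frac{(n-\kappa)\alpha\beta}{\kappa}<1,\qquad\mu=2^{-\kappa}+n2^{-m(1-\kappa)}<1.
\end{equation}
Put $H_k=(k+k_0)^{\beta/\kappa}$, where $k_0\geq1$ is so large that $\sum_{k\geq0}H_k^{-\kappa}<\varepsilon/2$. Constants below may depend on all these parameters.

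We define a tree of cubes, each with a \emph{weight} $w(Q)$. The root is $Q_0$, with level $0$ and weight $1$. The \emph{depth} $k(Q)$ of a tree cube is defined by requiring that $2^{-k(Q)}$ be the least weight among $Q$ and its ancestors. We call $Q$ \emph{stopped} if
$$w(Q)>2^{-k(Q)}H_{k(Q)},$$
and \emph{active} otherwise. A stopped cube has no children. At level $j$, apply Lemma \ref{lemma:block} with $\sigma=2^{-j-2}\varepsilon$, and rescale the result to each active cube $Q$. The children of $Q$ are the rescaled cubes of $\mathcal C$, with weight $w(Q)/2$, and those of $\mathcal E$, with weight $2^mw(Q)$. All tree cubes of level $j$ belong to one grid, of side $\ell_j\leq3^{-j}$. The stopping rule gives
\begin{equation}\label{equ:weights}
2^{-k}\leq w(Q)\leq2^{m-k}H_k,\qquad k=k(Q).
\end{equation}
In particular, the weights are bounded.

Let $g_j$ equal the rescaled basic mapping on the box over each active cube of level $j$, and the identity elsewhere. Put $f_0=\mathrm{id}$ and $f_{j+1}=f_j\circ g_j$. By induction, $f_j|\widehat Q$ is a similarity with ratio $w(Q)$ for every tree cube $Q$ of level $j$. Since $g_j$ preserves these boxes, the dilatations do not accumulate. Thus the mappings $f_j$ are uniformly quasiconformal and uniformly Lipschitz, and $|f_{j+1}-f_j|\lesssim\ell_j$. Their limit $f$ is Lipschitz and non-constant, and hence quasiconformal \cite{Vai71}. It agrees with $f_j$ outside the interiors of the boxes of level $j$, and $f(\widehat Q)=f_j(\widehat Q)$ for each of these boxes.

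By \eqref{equ:parameters}, the children $Q'$ of any tree cube $Q$ satisfy
\begin{equation}\label{equ:supermartingale}
\sum_{Q'}w(Q')^\kappa|Q'|\leq\mu\,w(Q)^\kappa|Q|.
\end{equation}
It follows that $\sum w(Q')^\kappa|Q'|\leq w(Q)^\kappa|Q|$ for every disjoint family of tree cubes $Q'\subset Q$. Applying this to maximal cubes gives
\begin{equation}\label{equ:doob}
\Bigl|\bigcup\{Q'\subset Q:w(Q')\geq\lambda w(Q)\}\Bigr|\leq\lambda^{-\kappa}|Q|,\qquad\lambda>0.
\end{equation}

Let $Z$ be the set of points that lie in tree cubes of every level. The maximal cubes of depth $k$ are disjoint and have weight $2^{-k}$. By \eqref{equ:doob}, the stopped cubes of depth $k$ have total measure at most $H_k^{-\kappa}$. Adding the losses allowed in Lemma \ref{lemma:block}, we obtain $|Z|>1-\varepsilon$. On the other hand, summing over the tree cubes of level $j$ and using \eqref{equ:supermartingale}, we have
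$$\sum(\diam f(Q))^n\lesssim\sum w(Q)^n|Q|\lesssim\sum w(Q)^\kappa|Q|\leq\mu^j.$$
Hence $\Hn(f(Z))=0$.

\subsection{Proof of Proposition \ref{prop:negative}}
It remains to estimate $\Theta$. For convenience, regard $\R^n$ as a tree cube of level $-1$, with side $\infty$, weight $1$, depth $0$, and only child $Q_0$. For $x\notin Z$, let $W(x)$ and $k(x)$ be the weight and depth of the smallest tree cube containing $x$. Put $W=0$ on $Z$. On the part of a tree cube $Q$ not covered by its children, $f$ is $Lw(Q)$-Lipschitz. Therefore $d\nu\lesssim W^n\,dx$.

Let $Q\subset Q_0$ be a tree cube of depth $k$. By \eqref{equ:weights}, $W\leq2^mH_kw(Q)$ at the points of $Q$ with $k(x)=k$. Integrating \eqref{equ:doob} shows that the integral of $W^n$ over these points is at most $Cw(Q)^nH_k^{n-\kappa}|Q|$. Apply this also to the maximal cubes of each depth $i>k$ inside $Q$. Since $H_i\leq(1+i-k)^{\beta/\kappa}H_k$, we obtain
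\begin{equation}\label{equ:cube_area}
\nu(Q)\lesssim\Bigl(w(Q)^nH_k^{n-\kappa}+\sum_{i>k}2^{-ni}H_i^{n-\kappa}\Bigr)|Q|\lesssim w(Q)^nH_k^{n-\kappa}|Q|.
\end{equation}

\begin{lemm}\label{lemma:density}
For every $x\in\R^n\setminus Z$ we have $\Theta(f(x))\lesssim H_{k(x)}^{n-\kappa}$.
\end{lemm}

\begin{proof}
By quasisymmetry, each ball $B_X(f(x),R)$ lies in a set $f(B)$, where $B=\overline B(x,r)$ and $\diam f(B)\lesssim R$. It thus suffices to prove, for all $r>0$, that
\begin{equation}\label{equ:ball_area}
\nu(B)\lesssim H_{k(x)}^{n-\kappa}(\diam f(B))^n.
\end{equation}
Let $Q$ be the smallest tree cube that contains $x$ and has side at least $r$, and let $j$ be its level. Let $Q^*$ be its parent, or $\R^n$ if $j=-1$. By Lemma \ref{lemma:block}(ii), $B\subset\overline{Q^*}$. All tree cubes in $Q^*$ of level at most $j+2$ have weight comparable to $w(Q)$ and depth at most $k(x)+3$.

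Let $\mathcal D$ be the family of tree cubes of level $j+2$ that meet $B$. If $r<\ell_{j+2}$, then $x$ lies in no tree cube of level $j+1$, and Lemma \ref{lemma:block}(ii) shows that $\mathcal D$ is empty. In all cases, therefore, $|\bigcup\mathcal D|\lesssim r^n$. Almost everywhere in $B\setminus\bigcup\mathcal D$ we have $W\lesssim w(Q)$. Together with \eqref{equ:cube_area}, this gives
$$\nu(B)\lesssim w(Q)^nH_{k(x)}^{n-\kappa}r^n.$$

On $\overline{Q^*}$, the mapping $f_{j+2}$ is a similarity with ratio $w(Q^*)$ composed with at most three $L$-bi-Lipschitz mappings. Moreover, $B$ contains two points at distance at least $r$ at which $f=f_{j+2}$. This is clear if $r<\ell_{j+2}$. If $r\geq\ell_{j+2}$, take the two points on a hyperplane of the grid of level $j+2$ that passes within $r/2$ of $x$. Hence $\diam f(B)\gtrsim w(Q)r$, and \eqref{equ:ball_area} follows.
\end{proof}

On $\R^n\setminus Q_0$ the mapping $f$ is the identity, and $\Theta$ is bounded there by Lemma \ref{lemma:density}. By \eqref{equ:weights}, the set $\{x\in Q_0\setminus Z:k(x)=k\}$ has $\nu$-measure at most $C2^{-nk}H_k^n$. Consequently,
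$$\int_{f(Q_0)}\exp(\Theta^\alpha)\,d\Hn\lesssim\sum_{k\geq0}2^{-nk}H_k^n\exp\bigl(C(k+k_0)^{(n-\kappa)\alpha\beta/\kappa}\bigr).$$
The series converges by \eqref{equ:parameters}. This proves Proposition \ref{prop:negative}, and with it Theorem \ref{thm:gehring} and Corollary \ref{cor:sharp}. \qed

\end{document}
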